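# Lyapunov exponents of Markov cocycles without irreducibility

Claude

*Autonomous unpublished manuscript*

**Abstract.** Duarte and Klein proved that the Lyapunov exponents and the Oseledets decomposition of totally irreducible cocycles over a strongly mixing Markov shift are continuous, and locally Hölder at spectral gaps. We remove irreducibility, in every dimension. At every cocycle the exponents are pointwise log-Hölder, and at every gap the sums of exponents and the Oseledets spaces are pointwise Hölder. For finite state spaces they are Hölder on a whole neighbourhood. For infinite state spaces this last statement is false.

## 1. Results

Let $K$ be a Markov kernel on a compact metric space $\Sigma$, with stationary probability $\mu$. As in [DK1], assume *strong mixing*: for some $C$ and $\rho<1$,
$$\Big|K^nf(x)-\int f\,d\mu\Big|\le C\rho^n\|f\|_\infty\quad\text{for all }x,\ n\text{ and bounded Borel }f.\tag{1.1}$$
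Let $(x_n)_{n\in\mathbb Z}$ be the stationary chain and $\sigma$ the shift.

A *cocycle* is a Borel map $A:\Sigma^2\to GL(d,\mathbb R)$ that is *$M$-bounded*, meaning $\|A^{\pm1}\|\le e^M$, for some $M\ge1$. Put $A^n=A(x_{n-1},x_n)\cdots A(x_0,x_1)$, and let $L_1\ge\dots\ge L_d$ be the Lyapunov exponents. A *section* is a Borel map $V$ from $\Sigma$ to a Grassmannian. It is *invariant* if $A(x_0,x_1)V(x_0)=V(x_1)$ almost surely. The cocycle is *irreducible* if it has no proper nonzero invariant section. The distance between two subspaces is the norm of the difference of their orthogonal projections.

Call $k$ a *gap* if $k\in\{0,d\}$ or $L_k>L_{k+1}$. For gaps $j<k$, let $E_{j,k}$ be the sum of the Oseledets spaces of $L_{j+1},\dots,L_k$, and set
$$\Delta_{j,k}(A,B)=\Big|\sum_{j<i\le k}\big(L_i(A)-L_i(B)\big)\Big|+\mathbb E\operatorname{dist}\big(E_{j,k}(A),E_{j,k}(B)\big).$$

### Previous results

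The main theorem of [DK1], which extends Le Page [LP], assumes that all exterior powers of $A$ are irreducible. It gives continuity of the exponents and Oseledets spaces, and local Hölder continuity at gaps. To my knowledge, the best results without that assumption are the following.

* **Continuity.** For i.i.d. matrices it is due to Bocker–Viana [BV] for $d=2$ and to Avila–Eskin–Viana [AEV] for all $d$. For Markov chains it is known for $d=2$ and finite $\Sigma$ (Malheiro–Viana [MV]; see also [BBB]).
* **Pointwise Hölder continuity at a gap.** For i.i.d. matrices it is due to Tall–Viana [TV] for $d=2$ and to Barrientos [Ba], who uses [AEV], for all $d$. See also [BSTV].
* **Pointwise log-Hölder continuity without a gap.** It is known for $d=2$ in the i.i.d. case [TV] and the finite Markov case [Ta]. In higher dimension it is known at semisimple i.i.d. laws with one-point spectrum (Liu–Viana [LV]).
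* **Hölder continuity on a neighbourhood.** The known theorems [CDKM, BM] assume a weakened form of irreducibility. Without it, only a weak-Hölder modulus is known, for finitely supported i.i.d. matrices with $d=2$ [DK2].

### New results

Call $B$ a *$\delta$-perturbation* of $A$ if

* **(P1)** $\mathbb P(\|B(x_0,x_1)-A(x_0,x_1)\|>\delta)\le\delta$, and
* **(P2)** $\operatorname{dist}(\wedge^kB(x_0,x_1)V(x_0),V(x_1))\le\delta$ almost surely, for every $k$ and every invariant section $V$ of $\wedge^kA$.

In particular, an $M$-bounded $B$ with $\|B-A\|_\infty\le\delta$ is a $C\delta$-perturbation.

**Theorem A.** *Let $A$ be any cocycle and $M\ge1$. There are $C,\alpha,\beta,\delta_0>0$ such that every $M$-bounded $\delta$-perturbation $B$ of $A$ with $\delta<\delta_0$ has the following properties.*

1. *Every gap of $A$ is a gap of $B$, and $\Delta_{j,k}(A,B)\le C\delta^\alpha$ for all gaps $j<k$ of $A$.*
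2. *$|L_i(B)-L_i(A)|\le C(\log1/\delta)^{-\beta}$ for all $i$.*

So the exponents, the Oseledets filtration and the Oseledets decomposition are continuous on the whole space of cocycles of [DK1].

**Corollary.** *In the Wasserstein–Hausdorff distance, all Lyapunov exponents of i.i.d. products are pointwise log-Hölder at every compactly supported law $\nu$ on $GL(d,\mathbb R)$.*

*Proof.* Take the $x_n$ i.i.d. with law $\nu\times\mathrm{Leb}$ on $\operatorname{supp}\nu\times[0,1]$, and let $A$ be the first coordinate of $x_0$. By independence, invariant sections are constant, hence preserved by all of $\operatorname{supp}\nu$. An optimal coupling therefore realizes any law at distance $\delta$ from $\nu$ as a $C\sqrt\delta$-perturbation of $A$. ∎

In the same way, Theorem A contains the continuity theorem of [AEV] and the main theorem of [Ba]. Its proof uses neither.

**Theorem B.** *Let $\Sigma$ be finite and $A$ any cocycle.*

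1. *For each $\eta>0$ there are $C,c>0$ such that, for all $n$ and all $B$ in a neighbourhood of $A$,*
$$\mathbb P\big(|\log\|B^n\|-nL_1(A)|>\eta n\big)\le Ce^{-cn}.$$
2. *If $j<k$ are gaps of $A$, there are $C,\alpha>0$ such that $\Delta_{j,k}(B,B')\le C\|B-B'\|_\infty^\alpha$ for all $B,B'$ in a neighbourhood of $A$.*

Part 2 improves [DK2] already for i.i.d. $2\times2$ matrices. It does not extend to general $\Sigma$:

**Theorem C.** *There are a strongly mixing system and an $SL(2,\mathbb R)$-cocycle $A$ with $L_1(A)>0$ such that $L_1$ is not uniformly continuous on any $\|\cdot\|_\infty$-neighbourhood of $A$.*

The kernel is fixed in these theorems, whereas [MV, Ta, CDKM] also vary it. Our $\beta$ is small, and in the setting of [Ta] the exponent $1/2$ proved there is better.

**Method.** As in [FK, BV, AEV], the task is to show that a perturbed orbit spends little time near a slow invariant subspace of $A$, the equator. For each scale $T$ we construct a subspace that $B$ almost preserves, except at steps of probability $O(1/T)$. This is a quantitative form of Furstenberg's argument on subspaces of maximal stationary mass. The dimension of the subspace is monotone in $T$, so it changes fewer than $d$ times. On a range of scales where it is constant, we show that long excursions near the equator contribute little.

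## 2. Preliminaries

Constants $C,c,\alpha>0$ may change from line to line. We freely use the Oseledets theorem and measurable selection. Using Borel orthonormal frames, we regard restrictions and quotients of an $M$-bounded cocycle as $M$-bounded cocycles. Recall that the top exponent of a block triangular cocycle is the largest top exponent of its diagonal blocks.

### Reduction to the first gap

If $L_1(G)>L_2(G)$, let $u_G$ and $s_G$ be unit vectors spanning $E_{0,1}(G)$ and $E_{1,d}(G)^\perp$. Angles are taken between lines. We have
$$\mathbb E\log|G^nu_G|=\mathbb E\log|(G^n)^{\mathsf T}(s_G\circ\sigma^n)|=nL_1(G).$$
To bound $\Delta_{j,k}$ it suffices to prove, when $L_1(A)>L_2(A)$, that $L_1(B)>L_2(B)$ and
$$|L_1(A)-L_1(B)|+\mathbb E\angle(u_A,u_B)+\mathbb E\angle(s_A,s_B)\le C\delta^\alpha,\qquad \mathbb P(|\langle s_A,u_A\rangle|\le z)\le Cz^\alpha.\tag{2.1}$$
We will do so using (P2) only for $k=1$.

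Indeed, (2.1) for the exterior powers controls $L_1+\dots+L_k$, $E_{0,k}$ and $E_{k,d}$ at each gap $0<k<d$. The sum of all exponents is $\mathbb E\log|\det|$, which changes by $O(\delta)$. For gaps $0<j<k<d$, let $\Pi$ be the projection onto $E_{j,d}(A)$ along $E_{0,j}(A)$. Applying $\Pi$ to unit vectors of $E_{j,k}(B)$ gives
$$\operatorname{dist}(E_{j,k}(A),E_{j,k}(B))\le(1+\|\Pi\|)\big[\operatorname{dist}(E_{j,d}(A),E_{j,d}(B))+\operatorname{dist}(E_{0,k}(A),E_{0,k}(B))\big].$$
Since $\|\Pi\|\le|\langle s_{\wedge^jA},u_{\wedge^jA}\rangle|^{-1}$ has a polynomial tail, the required bound follows.

### Time reversal

Replace $x_n$ by $x_{-n}$ and $A(x,y)$ by $A(y,x)^{\mathsf T}$. This preserves the exponents and the law of $\|A^n\|$, and exchanges $u$ and $s$. It preserves (P1), and also (P2) up to a constant factor, by taking orthogonal complements.

**In Sections 2–6, $(x_n)$ denotes the reversed chain.** Let $Q$ be its kernel, which is the adjoint of $K$. Let $\mathbb P_x$ be the law of the chain started at $x$, and $\mathcal F_n=\sigma(x_i:i\le n)$. We use three consequences of (1.1).

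* **(M1)** If $U\in\mathcal F_0$ and $V\in\sigma(x_i:i\ge n)$, then $|\mathbb P(U\cap V)-\mathbb P(U)\mathbb P(V)|\le C\rho^n\,\mathbb P(V)$.
* **(M2)** $\|f-\int f\|_1\le C\|f-Qf\|_1$ and $\|Q^nf-\int f\|_2\le C\rho^{n/2}\|f\|_2$.
* **(M3)** Let $|f|\le1$, and let $\xi_i$ be $\mathcal F_{(i+1)m}$-measurable with $|\xi_i|\le1$ and $\mathbb E(\xi_i|\mathcal F_{im})\ge f(x_{im})$. Then, uniformly in $m$,
$$\mathbb P\Big(\frac1J\sum_{i<J}\xi_i\le\int f\,d\mu-z\Big)\le Ce^{-cz^2J}\qquad(z>0).$$

Property (M1) is (1.1) together with the Markov property. Duality gives $\|Q^nf-\int f\|_1\le C\rho^n\|f\|_1$, and (M2) follows by summation and by interpolation.

In (M3), Azuma's inequality reduces the claim to $\xi_i=f(x_{im})$. The law of this sum is unchanged by time reversal. For the original chain, $f-\int f=g-K^mg$ with $\|g\|_\infty\le C$. So the centred sum is a bounded term plus a martingale with bounded increments, and Azuma's inequality applies again.

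### Three lemmas

For a cocycle $G$ put
$$a_m(G)=\frac1m\mathbb E\log\|G^m\|,\qquad b_m(G)=\frac1m\int\min_{|v|=1}\mathbb E_x\log|G^mv|\,d\mu(x).$$
The sequence $ma_m$ is subadditive and $mb_m$ is superadditive, so $b_m\le L_1\le a_m$.

**Lemma 1.** *Let $G$ be $M$-bounded and $v$ an $\mathcal F_0$-measurable unit vector. For all $m,n\ge1$ and $z>0$,*
$$\mathbb P\big(\log\|G^n\|\ge n(a_m+z)\big)+\mathbb P\big(\log|G^nv|\le n(b_m-z)\big)\le Ce^{-cz^2n/m},$$
*where $C,c$ depend only on $M$ and the chain.*

*Proof.* We may assume $z\le2M$ and $zn\ge8Mm$, since otherwise the bound is trivial. Cut $[0,n]$ into blocks of length $m$. The remainder contributes at most $Mm$. After dividing by $Mm$, apply (M3) to minus the logarithms of the norms of the blocks, and to the increments of $\log|G^{im}v|$. ∎

The next lemma is the Furstenberg–Kifer argument [FK].

**Lemma 2.** *Every cocycle $G$ has a nonzero invariant section $W$ with $L_1(G|_W)\le b:=\sup_mb_m(G)$.*

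*Proof.* Let $v_n(x)$ attain the minimum in $b_n$. Let $\nu_n$ be the average over $j<n$ of the laws of $(x_j,[G^jv_n(x_0)])$ on $\Sigma\times\mathbb{RP}^{d-1}$. These measures have first marginal $\mu$. By compactness of Young measures, a subsequence converges to some $\nu$ against all bounded functions that are measurable in $x$ and continuous in $v$. This class of functions is preserved by the Markov operator of the projective chain, and it contains $\phi(x,v)=\mathbb E_x\log|G^1v|$. So $\nu$ is stationary and $\int\phi\,d\nu\le b$.

For the projective chain started from $\nu$, Birkhoff's theorem shows that $\frac1n\log|G^nv|$ converges to an invariant variable of mean at most $b$. An invariant variable of a stationary Markov chain is a function of the initial state. Hence
$$W(x)=\{v:\ \limsup\tfrac1n\log|G^nv|\le b\quad\mathbb P_x\text{-a.s.}\}$$
is nonzero on a set of positive measure.

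The subspace $W(x)$ is measurable in $x$. Indeed it is the kernel of the quadratic form $\mathbb E_x\operatorname{dist}(v,S)^2$, where $S$ is the random space of vectors with growth rate at most $b$. The Markov property gives $G(x_0,x_1)W(x_0)\subset W(x_1)$ almost surely. By ergodicity $\dim W$ is constant, so $W$ is invariant. ∎

**Lemma 3.** *Let $G$ be $M$-bounded, $\gamma>0$ and $\eta=\gamma/100$. Suppose that for each $n$, outside probability $C_0e^{-c_0n}$,*
$$e^{-\eta n}\le\|G^n\|\le e^{\eta n},\qquad\|\wedge^2G^n\|\le e^{-\gamma n}.$$
*Then $L_1(G)>L_2(G)$. Moreover, outside probability $Ce^{-cn}$, for some $\lambda=\pm\|G^n\|$,*
$$\|G^n-\lambda\,(u_G\circ\sigma^n)\,s_G^{\mathsf T}\|\le e^{-\gamma n/2},\qquad|\langle s_G,u_G\rangle|\ge e^{-5\eta n}.$$
*The constants depend only on $M,\gamma,C_0,c_0$.*

*Proof.* We have $L_1\ge-\eta$ and $L_1+L_2\le-\gamma$, which gives the gap.

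The angle between the top right singular vectors of $G^n$ and $G^{n+1}$ is at most $Ce^{2M}\|\wedge^2G^n\|/\|G^n\|^2$, and these vectors converge to $\pm s_G$. Summing, the $n$-th one is within $Ce^{-(\gamma-2\eta)n}$ of $\pm s_G$, outside probability $Ce^{-cn}$. The same holds for the top left singular vectors of $G^n\circ\sigma^{-n}$ and $\pm u_G$. The singular value decomposition now gives the first estimate for large $n$.

Apply that estimate to both halves of $G^{2n}$:
$$e^{-2\eta n}\le e^{2\eta n}|\langle s_G,u_G\rangle|\circ\sigma^n+3e^{\eta n-\gamma n/2}.$$
The second estimate follows by stationarity. ∎

## 3. Almost invariant sections

Let $B$ be any $M$-bounded cocycle, and let $h$ be a bounded random positive integer independent of the chain. Define the *depth* of a subspace $W$ by
$$Y(W)=\log\frac{\|B^h\|}{\|B^h|_W\|},\qquad Y(0)=\infty,$$
and write $Y(v)=Y(\mathbb Rv)$. Put $\theta=8^{-d}$ and $p=8^{-d-1}$.

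**Lemma 4.** *There are $C,t_0$, depending only on $d$, $M$ and the chain, and sections $W_t$ for $t\ge t_0$, whose dimension $k(t)<d$ is nonincreasing in $t$, such that:*

* **(a)** $\mathbb P\big(\operatorname{dist}(B(x_0,x_1)W_t(x_0),W_t(x_1))>e^{-\theta t}\big)\le C/t$.
* **(b)** $\mathbb P\big(Y(W_t(x_0))>\theta t\big)\ge7/8$.
* **(c)** *If $t\le T$ and $k(t)=k(T)$, then $\mathbb P\big(Y(v(x_0))\le t\big)\ge p$ for every Borel unit vector $v(x)\perp W_T(x)$.*

*Proof.* Let $\chi_t$ equal $0$ on $[0,t]$, equal $1$ on $[2t,\infty]$, and be affine in between. Set
$$F_t(x,W)=\mathbb E_x\chi_t(Y(W)),\qquad\psi_{k,t}(x)=\max_{\dim W=k}F_t(x,W).$$
Because $(B^h\circ\sigma)B^1=(B^1\circ\sigma^h)B^h$, the depth of $W$ at time $0$ and the depth of $B^1W$ at time $1$ differ by at most $4M$. Thus
$$|F_t(x,W)-\mathbb E_xF_t(x_1,B^1W)|\le4M/t.\tag{3.1}$$
So $\psi_{k,t}-Q\psi_{k,t}\le4M/t$. This difference has mean zero, so (M2) gives
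$$\Big\|\psi_{k,t}-\int\psi_{k,t}\Big\|_1\le C/t.\tag{3.2}$$

Write $t^{(k)}=8^{-k}t$ and $\epsilon_k=8^{k-d-1}$. Let $k=k(t)$ be the largest index with $\int\psi_{k,t^{(k)}}\ge1-\epsilon_k$. The index $0$ qualifies and $d$ does not. Since $\psi_{k,t}$ decreases with $t$, so does $k(t)$. Let $W_t(x)$ attain the maximum in $\psi_{k,t^{(k)}}(x)$. Then (b) holds.

Call $x$ *$t$-regular* if
$$\psi_{k,t^{(k)}}(x)\ge1-2\epsilon_k\quad\text{and}\quad\psi_{k+1,t^{(k+1)}}(x)\le1-7\epsilon_k.$$
By (3.2) and the maximality of $k$, the other states have measure at most $C/t$.

If $v$ is a unit vector with $\operatorname{dist}(v,W)\ge e^{-z}$, every unit vector of $W+\mathbb Rv$ has the form $w+\lambda v$ with $w\in W$, $|w|\le2e^z$ and $|\lambda|\le e^z$. Therefore
$$Y(W+\mathbb Rv)\ge\min\{Y(W),Y(v)\}-z-\log3.$$
Take $z=t^{(k+1)}$, $\dim W=k$ and $t$ large. If both depths exceed $t^{(k)}$, then $Y(W+\mathbb Rv)\ge2t^{(k+1)}$. At a $t$-regular state we conclude that
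$$\mathbb P_x(Y(W)>t^{(k)})+\mathbb P_x(Y(v)>t^{(k)})\le2-7\epsilon_k\quad\text{whenever }\operatorname{dist}(v,W)\ge e^{-\theta t}.\tag{3.3}$$

To prove (a), note that $\psi_{k,t^{(k)}}(x_1)-F_{t^{(k)}}(x_1,B^1W_t(x_0))$ is nonnegative, and has mean at most $C/t$ by (3.1). Outside probability $C/t$, it is at most $\epsilon_k$ and $x_1$ is $t$-regular. In that case take $x=x_1$, $W=W_t(x_1)$ and any unit $v\in B^1W_t(x_0)$. The left side of (3.3) is at least $2-5\epsilon_k$, so $\operatorname{dist}(v,W)<e^{-\theta t}$.

To prove (c), apply (3.3) with $W=W_T(x)$ at states that are both $t$-regular and $T$-regular. The first term is at least $1-2\epsilon_k$, so $\mathbb P_x(Y(v)\le t)\ge5\epsilon_k\ge5p$. Integrate over these states. ∎

## 4. The lower bound at a gap

**Proposition 5.** *If $L_1(A)>L_2(A)$, then $L_1(B)\ge L_1(A)-C\delta^\alpha$ for all $M$-bounded $\delta$-perturbations $B$ with $\delta$ small.*

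### 4.1. Setup

Multiplying the cocycles by a scalar and enlarging $M$, assume that $L_1(A)=0$ and that $A$ is $M$-bounded. Fix $\gamma\in(0,1)$ with $L_2(A)<-\gamma$, and put $\eta=\gamma/100$.

Let the *equator* $\mathcal E$ be an invariant section of maximal dimension with $L_1(A|_{\mathcal E})<0$, allowing $\mathcal E=0$. Then $L_1(A|_{\mathcal E})\le L_2(A)<-\gamma$. By maximality, every nonzero invariant section of the quotient $A/\mathcal E$ has top exponent $0$. Lemma 2 gives $\sup_mb_m(A/\mathcal E)=0$. By Lemma 1, for each $\mathcal F_0$-measurable $v$, outside probability $Ce^{-ci}$,
$$\begin{gathered}\|A^i\|\le e^{\eta i},\qquad\|\wedge^2A^i\|\le e^{-\gamma i},\qquad\|A^i|_{\mathcal E}\|\le e^{-\gamma i},\\ \operatorname{dist}(A^iv,\mathcal E(x_i))\ge e^{-\eta i}\operatorname{dist}(v,\mathcal E(x_0)).\end{gathered}\tag{4.1}$$
In particular Lemma 3 applies to $A$.

Let $\ell$ be the largest integer with $\delta\le e^{-10MN}$, where $N=\lceil8M\ell/\eta\rceil$. Thus $\ell\asymp\log(1/\delta)$, and we assume $\ell$ is large. Constants depend only on $A$, $M$ and the chain. The symbol $o(1)$ refers to $\ell\to\infty$, uniformly in all other parameters. An event is *negligible* if its probability is at most $Ce^{-c\ell}$. By (P1), outside a negligible event,
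$$\|B^i-A^i\|\le e^{-8MN}\qquad(i\le N).\tag{4.2}$$

Put $r(x,v)=\operatorname{dist}(v,\mathcal E(x))/|v|$. By (P2), almost surely for all $v\ne0$,
$$e^{-2M}r(x_0,v)-\delta\le r(x_1,B^1v)\le e^{2M}r(x_0,v)+\delta.\tag{4.3}$$
We record five facts, in which $v$ is an $\mathcal F_0$-measurable unit vector.

**(F1)** *If $r(x_0,v)\ge e^{-\ell}$, then $r(x_i,B^iv)\ge e^{-6M\ell}$ for all $i\le2\ell$.*

This follows by iterating (4.3).

**(F2)** *Outside a negligible event, $r(x_0,v)\ge e^{-\ell}$ implies $r(x_\ell,B^\ell v)\ge e^{-\ell}$.*

With $r=r(x_0,v)$, (4.1) gives $r(x_\ell,A^\ell v)\ge e^{-\eta\ell}r/(e^{-\gamma\ell}+e^{\eta\ell}r)\ge2e^{-\ell}$. Now use (4.2).

**(F3)** *Put $u'=u_A\circ\sigma^N$. Outside a negligible event, $\|B^N-\lambda u's_A^{\mathsf T}\|\le2e^{-\gamma N/2}$ with $|\lambda|\le e^{\eta N}$, and $r(x_0,v)\ge e^{-8M\ell}$ implies $|\lambda\langle s_A,v\rangle|\ge e^{-3\eta N}$.*

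This follows from Lemma 3 and (4.2), since (4.1) gives $|A^Nv|\ge e^{-2\eta N}$.

**(F4)** *For each $i\ge1$ there is an event $\Omega_i$ of probability at least $1-Ce^{-ci}$ on which the following holds. If $r(x_a,B^aw)\le e^{-\ell}$ for all $0\le a<i$, then $|B^iw|\le e^{-\gamma i}|w|$.*

This is vacuous if $\mathcal E=0$. Otherwise fix $m_0$ with $\mathbb E\log(2\|A^{m_0}|_{\mathcal E}\|)<-\gamma m_0$. By (P1) the same holds for $B$, with a uniform margin. If $r(x_0,w)\le e^{-\ell}$, then $|B^{m_0}w|\le2\|B^{m_0}|_{\mathcal E}\|\,|w|$. Multiply over blocks and apply (M3).

**(F5)** *For all $m\ge\ell$, $\mathbb E\log^+\|B^m\|\le o(1)\,m$.*

The left side is subadditive in $m$. For fixed $m_0$ it tends to $\mathbb E\log^+\|A^{m_0}\|$ as $\delta\to0$, and $\frac1{m_0}\mathbb E\log^+\|A^{m_0}\|\to0$ as $m_0\to\infty$.

### 4.2. A bootstrap

Fix a Borel unit vector $v_0=v_0(x_0)\perp\mathcal E(x_0)$, and put $v_j=B^jv_0/|B^jv_0|$. Call a time $j\ge0$ *good* if $r(x_j,v_j)\ge e^{-\ell}$. Time $0$ is good. Let $\tau_j$ be the time elapsed since the last good time $\le j$, and set
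$$\varphi_n=\frac1n\sum_{j<n}\mathbb P(\tau_j\ge\ell).$$
By (F1) and (F3), outside a negligible event, $\tau_j<\ell$ implies $\angle(v_{j+N},u_A\circ\sigma^{j+N})\le e^{-c\ell}$. Also $\mathbb E\log|A^1u_A|=0$. Summing the one-step expansions along $(v_j)$ and using (P1), we obtain
$$a_n(B)\ge-C_1\varphi_n-Ce^{-c\ell}-C\ell/n.\tag{4.4}$$
Put $\varepsilon=p\eta/(8C_1)$.

**Claim.** *For $\ell$ large and every $n$, if $\varphi_n\le\varepsilon$ then $\varphi_n\le Ce^{-c\ell}$.*

The Claim implies the proposition. Indeed $\varphi_n=0$ for $n\le\ell$, and $\varphi_{n+1}\le\varphi_n+1/n$. By induction, $\varphi_n\le Ce^{-c\ell}$ for all $n$. Now let $n\to\infty$ in (4.4).

To prove the Claim, fix $n$ with $\varphi_n\le\varepsilon$ and put
$$f(t)=\frac1n\sum_{j<n}\mathbb P(\ell\le\tau_j<t),$$
so that $f(n)=\varphi_n$. The quantity $\frac1n\sum_{j<n}\mathbb P(\tau_j=i)$ is nonincreasing in $i$, because $\tau_j=i+1$ implies $\tau_{j-1}=i$. At $i=\ell$ it is at most $Ce^{-c\ell}$, by (F2). Hence, for integers $t\ge2\ell$ and $R\ge1$,
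$$f(t)\le Cte^{-c\ell},\qquad f(Rt)\le2Rf(t).\tag{4.5}$$
We may therefore assume $n>\ell^4$.

Apply Lemma 4 with $h$ uniform on $\{1,\dots,n\}$. We will prove that
$$f(T)\le C\ell^5\big(f(t)+e^{-c\ell}\big)\quad\text{for integers }\ell^2\le t\le T\le n/\ell\text{ with }k(t)=k(T).\tag{4.6}$$
The integers in $[\ell^2,n/\ell]$ split into at most $d$ intervals on which $k$ is constant. Use (4.6) on each interval, and (4.5) at the two ends and at the junctions. This gives $f(n)\le C\ell^{5d+3}e^{-c\ell}$, which proves the Claim.

### 4.3. Proof of (4.6)

By (4.5) we may assume $T>\ell^5t$. Write $W=W_T$.

**Step 1: an initial block rarely causes cancellation.** For $\ell\le m\le n/\ell$ put $H_m=B^h\circ\sigma^m$, so that $B^{h+m}=H_mB^m$. We claim
$$\mathbb P\big(\|B^{h+m}\|<e^{-\eta m}\|H_m\|\big)\le p/4.\tag{4.7}$$
Let $Z=\log\|H_m\|-\log\|B^{h+m}\|$. Averaging over $h$ telescopes:
$$\mathbb EZ=\frac1n\sum_{i=1}^m\big(\mathbb E\log\|B^i\|-\mathbb E\log\|B^{n+i}\|\big)\le-ma_n(B)+2Mm^2/n.$$
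Also $Z\ge-\log^+\|B^m\|$. By (4.4) and (F5), $\mathbb EZ^+\le(C_1\varepsilon+o(1))m$. Markov's inequality gives (4.7).

Replacing $h$ by $h+m$ in the definition of $Y$ changes probabilities by at most $m/n=o(1)$. We use this in the next two steps.

**Step 2: $W$ lies near the equator.** Let $r_W(x)$ be the maximum of $r(x,\cdot)$ on $W(x)\setminus\{0\}$, with $r_W=0$ if $W=0$. Put
$$\Sigma_1=\{r_W\ge e^{-7M\ell}\},\qquad\Sigma_2=\{r_W\ge e^{-8M\ell}\}.$$
We show that $\mu(\Sigma_1)\le C/T$.

Suppose $x_0\in\Sigma_2$, and let $v\in W(x_0)$ be a unit vector attaining $r_W$. Discard the exceptional events of (F3) and of (4.7) with $m=N$. Then
$$e^{-\eta N}\|H_N\|\le\|H_NB^N\|\le e^{\eta N}|H_Nu'|+2e^{-\gamma N/2}\|H_N\|,$$
so $|H_Nu'|\ge e^{-3\eta N}\|H_N\|$. By (F3) again, $|H_NB^Nv|\ge e^{-7\eta N}\|H_N\|$. The depth of $W(x_0)$ at horizon $h+N$ is thus at most $(M+7\eta)N<\theta T$. By Lemma 4(b),
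$$\mu(\Sigma_2)\le1/8+p/4+o(1)\le1/4.$$

Fix $i_0$ such that the factor $C\rho^{i_0}$ in (M1) is at most $1/4$. Then
$$\mathbb P(x_0\notin\Sigma_2,\ x_{i_0}\in\Sigma_1)\ge\mu(\Sigma_1)/2.$$
At a step where the exceptional event of Lemma 4(a) does not occur, (4.3) gives $r_W(x_{i+1})\le e^{2M}r_W(x_i)+\delta+e^{-\theta T}$. For large $\ell$, $i_0$ such steps cannot lead from the complement of $\Sigma_2$ into $\Sigma_1$. Hence $\mu(\Sigma_1)\le2i_0C/T$.

**Step 3: no vector is slow modulo $W$.** Call a pair $(x,y)$ *rare* if $x\in\Sigma_1$ or $\operatorname{dist}(B(x,y)W(x),W(y))>e^{-\theta T}$. By Step 2 and Lemma 4(a),
$$q:=\mathbb P\big((x_0,x_1)\text{ is rare}\big)\le C/T.$$
Call a time interval *clean* if none of its steps is rare.

Choose an orthogonal map $R(x,y)$ taking $B(x,y)W(x)$ to $W(y)$, with $\|R-I\|$ at most twice the distance between these spaces. The cocycle $\tilde B=RB$ is $M$-bounded and preserves $W$. Let $G$ be its quotient cocycle on $W^\perp$. Put $S=\lfloor T/\ell\rfloor$. On a clean interval $[0,i]$ with $i\le S$,
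$$\|B^i-\tilde B^i\|\le e^{-\theta T/2}.\tag{4.8}$$
Consequently, on such an interval every nonzero $w\in W(x_0)$ satisfies the hypothesis of (F4).

Let $\ell t\le m\le\ell^2t$, and let $v=v(x_0)\perp W(x_0)$ be a Borel unit vector. We claim that
$$\mathbb P\big(|G^mv|\ge e^{-5\eta m}\big)\ge p/2.\tag{4.9}$$
By Lemma 4(c) and Step 1, with probability at least $3p/4-o(1)$,
$$\|H_{2m}\|\,|B^{2m}v|\ge|B^{h+2m}v|\ge e^{-t}\|B^{h+2m}\|\ge e^{-t-2\eta m}\|H_{2m}\|,$$
and so $|B^{2m}v|\ge e^{-3\eta m}$.

With probability $1-o(1)$, the interval $[0,2m]$ is clean, the event $\sigma^{-m}\Omega_m$ occurs, and both halves of $B^{2m}$ have norm at most $e^{\eta m}$ (by (F5)). In that case write $\tilde B^mv=w+G^mv$, where $w\in W(x_m)$ and $|w|\le2e^{\eta m}$. By (4.8) and (F4),
$$|B^{2m}v|\le2e^{(\eta-\gamma)m}+e^{\eta m}\big(|G^mv|+e^{-\theta T/2}\big).$$
The two bounds on $|B^{2m}v|$ give (4.9).

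Now suppose that $b_m(G)\le-6\eta$ and $\ell t\le m\le Jm\le\ell^2t$. Take $v$ attaining the minimum in $b_{Jm}(G)$, and put $X=\frac1{Jm}\log|G^{Jm}v|$. Lemma 1 gives $\mathbb E(b_m-X)^+\le C/\sqrt J$, while (4.9) gives $\mathbb E(X-b_m)^+\ge p\eta/2$. For a large constant $J$,
$$b_{Jm}(G)\ge b_m(G)+p\eta/4.$$
Start from $m=\ell t$. Since $b_m\ge-M$, a bounded number of iterations produces $m\le C\ell t\le\ell^2t$ with $b_m(G)>-6\eta$. By Lemma 1, for every $\mathcal F_0$-measurable nonzero $v\perp W(x_0)$ and every $i$,
$$\mathbb P\big(|G^iv|\le e^{-7\eta i}|v|\big)\le Ce^{-ci/(\ell^2t)}.\tag{4.10}$$

**Step 4: counting long excursions.** Fix $j<n$ and consider the event $\ell^3t\le\tau_j<S$. Put $j_0=j-\tau_j$. There are two cases.

*The interval $[j_0+2\ell,j]$ is clean.* Then $x_{j_0+2\ell}\notin\Sigma_1$. By (F1), the component of $v_{j_0+2\ell}$ orthogonal to $W$ has norm at least $e^{-7M\ell}$. Let $j_1$ be the first multiple of $t$ that is at least $j_0+2\ell$. By (4.8), the component $\bar v$ of $v_{j_1}$ orthogonal to $W$ has norm at least $e^{-3Mt}$.

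Put $i=j-j_1$, so that $\ell^3t/2\le i\le S$. No time in $[j_1,j]$ is good. If $\sigma^{-j_1}\Omega_i$ occurs, then (F4) and (4.8) give
$$|(G^i\circ\sigma^{j_1})\bar v|\le e^{-\gamma i}+e^{-\theta T/2}\le e^{-7\eta i}|\bar v|.$$
For each fixed value of $j_1$, the vector $\bar v$ is $\mathcal F_{j_1}$-measurable. Sum the bounds (F4) and (4.10) over the multiples $j_1$ of $t$ with $j-j_1\ge\ell^3t/2$. This case has probability at most $C\ell^2e^{-c\ell}$.

*Some pair $(x_a,x_{a+1})$ with $j_0+2\ell\le a<j$ is rare.* Then $j-S<a<j$ and $\ell\le\tau_{a-\ell}<S$. For fixed $a$, (M1) gives
$$\mathbb P\big(\ell\le\tau_{a-\ell}<S,\ (x_a,x_{a+1})\text{ rare}\big)\le q\big(\mathbb P(\ell\le\tau_{a-\ell}<S)+C\rho^\ell\big).$$

Sum over $a$, add the first case, and average over $j<n$:
$$f(S)\le f(\ell^3t)+C\ell^2e^{-c\ell}+Sq\big(f(S)+C\rho^\ell\big).$$
Since $Sq\le C/\ell\le1/2$, the term $Sq\,f(S)$ can be absorbed on the left. By (4.5), $f(T)\le4\ell f(S)$ and $f(\ell^3t)\le2\ell^3f(t)$. This proves (4.6), and with it Proposition 5. ∎

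## 5. Proof of Theorem A

### Part 1

We keep the notation of Section 4 and prove (2.1). The argument is a quantitative form of the principle of [BP] that continuity of the exponents forces continuity of the Oseledets spaces.

The tail bound in (2.1) follows from Lemma 3. For a fixed large $m$ and small $\delta$ we have $L_1(B)+L_2(B)\le a_m(\wedge^2B)<-\gamma$. With Proposition 5, this gives $L_1(B)>L_2(B)$. Set
$$z=|\langle s_A,u_B\rangle|,\qquad\hat z=\max(z,e^{-8\eta N}),\qquad\Lambda=|(A^N)^{\mathsf T}(s_A\circ\sigma^N)|,$$
$$X=\log\frac{|B^Nu_B|\;\hat z\circ\sigma^N}{\Lambda\,\hat z}.$$
Then $|X|\le CN$, and $\mathbb EX=NL_1(B)$ by stationarity.

Outside a negligible event, Lemma 3 and (4.2) give $\Lambda\ge e^{-7\eta N}$ and
$$|B^Nu_B|\;z\circ\sigma^N=|\langle s_A\circ\sigma^N,B^Nu_B\rangle|\le\Lambda z+e^{-\gamma N/2},$$
$$|B^Nu_B|\,e^{-8\eta N}\le e^{-7\eta N}z+2e^{-\gamma N/2}\le\Lambda z+2e^{-\gamma N/2}.$$
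Hence $e^X\le z/\hat z+e^{-\gamma N/4}$. So $X\le e^{-\gamma N/4}$, and $X\le-1$ if in addition $z\le e^{-9\eta N}$. Taking expectations,
$$NL_1(B)+\mathbb P(z\le e^{-9\eta N})\le CNe^{-c\ell}.$$

This gives $L_1(B)\le C\delta^\alpha$. With Proposition 5, it also shows that $z>e^{-9\eta N}$ outside a negligible event. The rank-one approximation of $A^N$ and (4.2) then place the line of $B^Nu_B$, which is the line of $u_B\circ\sigma^N$, within $Ce^{10\eta N-\gamma N/2}$ of $u_A\circ\sigma^N$. Thus $\mathbb E\angle(u_A,u_B)\le C\delta^\alpha$.

This argument used only stationarity, (4.2), the conclusion of Lemma 3 and the lower bound on $L_1(B)$. All of these are invariant under transposition and time reversal. The same bound therefore holds for $\mathbb E\angle(s_A,s_B)$. ∎

### Part 2

We first obtain a polynomial rate of convergence for $a_n(A)$.

**Irreducible blocks.** Let $G$ be irreducible, of dimension at most $d$. We claim that
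$$\mathbb E\operatorname{dist}(G^1W(x_0),W(x_1))$$
is bounded away from zero over proper nonzero sections $W$. The argument is the one used in [DK1] to show that irreducibility is an open condition.

If the claim fails, take sections $W_j$ of one dimension for which these expectations are summable. Almost surely, for every $m$,
$$\operatorname{dist}\big((G^m\circ\sigma^{-m})W_j(x_{-m}),W_j(x_0)\big)\to0.$$
Condition on a typical value $x_0=o$, and pass to a subsequence along which $W_j(o)$ converges. The set where $W_j$ converges has full $K^m(o,\cdot)$-measure for all $m$, hence full $\mu$-measure. The limit is an invariant section, a contradiction.

By Lemma 4(a), there is therefore a $t$ such that $k(t)=0$ for every choice of $h$. Taking $h=n$ in Lemma 4(c), we get
$$\mathbb P\big(|G^nv(x_0)|\ge e^{-t}\|G^n\|\big)\ge p\quad\text{for all }n\text{ and all Borel unit }v.\tag{5.1}$$

Normalize $L_1(G)=0$. Put $X_n=\frac1n\log\|G^n\|$, $X_n(v)=\frac1n\log|G^nv|$ and $g_n=a_n-b_n$. Let $e_n$ be the supremum of the $L^2$ norms of $X_n$ and of all $X_n(v)$ with $v$ an $\mathcal F_0$-measurable unit vector.

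Cut $[0,Jm]$ into $J$ blocks, and split each block term into its conditional mean and a martingale difference. Orthogonality of the differences and the $L^2$ bound in (M2) give
$$b_m-\zeta\le X_{Jm}(v)\le X_{Jm}\le a_m+\zeta$$
for some $\zeta\ge0$ with $\|\zeta\|_2\le Ce_m/\sqrt J$. Since $b_m\le0\le a_m$,
$$e_{Jm}\le g_m+Ce_m/\sqrt J.$$
Applying (5.1) to the vector that attains the minimum in $b_{Jm}$ gives
$$g_{Jm}\le(1-p)g_m+Ce_m/\sqrt J+t/(Jm).$$
For $J$ large, $w_m=g_m+\frac p2e_m$ thus satisfies $w_{Jm}\le(1-\frac p2)w_m+t/(Jm)$. Hence $e_m\le Cm^{-2\beta}$ along powers of $J$, for some $\beta\in(0,1/2]$.

**General cocycles.** Normalize $L_1(A)=0$, and put $A$ in block triangular form with irreducible diagonal blocks $G_i$. Since $L_1(G_i)\le0$, we have $\mathbb E\log^+\|G_i^m\|\le Cm^{1-2\beta}$ along the powers $m$ of a common $J$.

Let $n=m^2$. Each block of $A^n$ is a sum of at most $(n+d)^d$ products. Each product contains fewer than $d$ off-diagonal factors and at most one run of each $G_i$. Therefore
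$$\log\|A^n\|\le\sum_i\sum_{j<m}\log^+\|G_i^m\circ\sigma^{jm}\|+Cm.$$
So $a_n(A)\le L_1(A)+Cn^{-\beta}$ along the powers $n$ of $J^2$.

By (P1), $L_1(B)\le a_n(B)\le a_n(A)+Ce^{Cn}\delta$. Choose $n$ comparable to a small multiple of $\log(1/\delta)$, and apply this to all exterior powers. With $\Lambda_i=L_1+\dots+L_i$, we get
$$\Lambda_i(B)\le\Lambda_i(A)+C(\log1/\delta)^{-\beta}\quad\text{for all }i.$$

Between consecutive gaps of $A$, the function $i\mapsto\Lambda_i(A)$ is affine, while $i\mapsto\Lambda_i(B)$ is concave. Part 1 therefore gives $\Lambda_i(B)\ge\Lambda_i(A)-C\delta^\alpha$ for all $i$. Part 2 follows. ∎

## 6. Proof of Theorem B

We change the norm, depending on $B$, so that the limits as $B\to A$ have no slow invariant section. The idea is modelled on the choice of lattice in Ribet's lemma [Ri].

### Part 1

The upper deviation bound follows from Lemma 1 and the continuity of $a_m$. We prove the lower bound. Write $L=L_1(A)$, and let $A$ and all nearby $B$ be $M$-bounded.

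**Modules.** The states and transitions of positive probability form a strongly connected graph. Let $\mathcal R$ be the free real algebra on its vertices and edges. A cocycle $B$ makes $V=\bigoplus_xV_x$, with $V_x=\mathbb R^d$, an $\mathcal R$-module. A vertex acts as the projection onto its summand. An edge $(x,y)$ acts as $B(x,y):V_x\to V_y$, and as zero on the other summands. Write $w_B$ for the action of $w\in\mathcal R$. Submodules are exactly invariant sections.

Choose a composition factor $S$ of $A$ with $L_1(S)=L$. Non-isomorphic finite-dimensional simple modules have distinct maximal ideals as annihilators. By the Chinese remainder theorem, some $a\in\mathcal R$ acts as the identity on $S$ and as zero on every factor of $A$ not isomorphic to $S$. The spectrum of $a_A$ lies in $\{0,1\}$. For $B$ near $A$, let $\pi_B\ne0$ be the spectral projection of $a_B$ for the disc $|z-1|<1/2$. It is continuous in $B$.

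**A seminorm.** Put $\kappa=2|\Sigma|e^{M+2}$ and
$$N_B(v)^2=\sum_w\kappa^{-2|w|}|\pi_Bw_Bv|^2.$$
The sum runs over all paths $w$, including those of length $|w|=0$. The summands $V_x$ are orthogonal for this seminorm, and
$$N_B(v)\le C|v|,\qquad N_B(e_Bv)\le\kappa N_B(v)\ \text{ for edges }e,\qquad|\pi_Bv|\le|\Sigma|^{1/2}N_B(v).\tag{6.1}$$
Its kernel $Z_B$ is thus a proper submodule. In $N_B$-orthonormal bases, $V/Z_B$ defines a cocycle $\bar B$ with $\|\bar B\|\le\kappa$.

Each edge lies on a cycle of length at most $|\Sigma|$. The determinant of $\bar B$ around this cycle is a product of eigenvalues of the corresponding product for $B$, so its modulus is bounded below. Hence $\bar B$ is $M'$-bounded, with $M'$ independent of $B$.

**Claim.** *There is $m_1$ such that $\max_{m\le m_1}b_m(\bar B)>L-\eta/2$ for all $B$ near $A$.*

Suppose not. Take $B_j\to A$ with $b_m(\bar B_j)\le L-\eta/2$ for all $m\le j$. Along a subsequence, $Z_{B_j}$ converges to a submodule $Z$ for $A$, and $\bar B_j$ converges to a cocycle $G$. Then
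$$\sup_mb_m(G)\le L-\eta/2.\tag{6.2}$$

Every element of $\mathcal R$ has the same trace on $G$ as on $A/Z$. In characteristic zero, traces determine composition factors. So every composition factor of $G$ is a factor of $A$. The triangular form of $G$ then gives $\|w_G\|\le Ce^{(M+1)|w|}$ for all paths $w$. By continuity at one large fixed length and submultiplicativity, $\|w_{\bar B_j}\|\le C'e^{(M+2)|w|}$ for all $w$ and all large $j$.

Let $B=B_j$, and let $\bar v$ be the class of $v$ in $V/Z_B$. By (6.1),
$$|\pi_Bw_Bv|\le Ce^{(M+2)|w|}|\bar v|.$$
So paths longer than some constant $i_0$ contribute at most half of $N_B(v)^2=|\bar v|^2$. Some path with $|w|\le i_0$ therefore satisfies $|\pi_Bw_Bv|\ge c|\bar v|$. Since $\pi_B^2=\pi_B$, the last inequality in (6.1) gives $N_B(\pi_Bw_Bv)\ge c'|\bar v|$.

The map induced by $\pi_B$ on $V/Z_B$ is the spectral projection of $a_{\bar B}$ for the same disc. Passing to the limit,
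$$\max_{|w|\le i_0}|\pi_Gw_G\bar v|\ge c'|\bar v|\quad\text{for all }\bar v.$$
Thus $a$ does not act as zero on any simple submodule of $G$, and every such submodule is isomorphic to $S$. Every nonzero invariant section of $G$ consequently has top exponent at least $L$. This contradicts (6.2) and Lemma 2, and proves the Claim.

**Conclusion.** Since $\pi_A\ne0$ and the graph is strongly connected, for each $x$ there are a unit vector $v_x\in V_x$ and a path $w$ with $\pi_Aw_Av_x\ne0$. So $|\bar v_x|=N_B(v_x)\ge c$ for $B$ near $A$. Moreover
$$|\bar B^n\bar v_{x_0}|=N_B(B^nv_{x_0})\le C\|B^n\|.$$
The Claim and Lemma 1, applied to $\bar B$, give the lower deviation bound. ∎

### Part 2

By the reduction in Section 2, we may assume $L_1(A)=0>-\gamma>L_2(A)$. Use Part 1 with $\eta=\gamma/100$, and Lemma 1 for $\wedge^2B$. They show that Lemma 3 holds with uniform constants for all $B$ near $A$.

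Let $B,B'$ be two such cocycles at distance $\delta$. Choose $n\asymp\log(1/\delta)$ with $\|B^n-B'^n\|\le e^{-\gamma n/2}$. Outside probability $Ce^{-cn}$, the two rank-one approximations have norm at least $e^{-\eta n}$ and differ by at most $3e^{-\gamma n/2}$. Hence
$$\mathbb E\angle(u_B,u_{B'})+\mathbb E\angle(s_B,s_{B'})\le C\delta^\alpha.$$
Since $L_1(B)=\mathbb E\log|B^1u_B|$, we obtain (2.1) for the pair $B,B'$, with uniform constants. ∎

## 7. Proof of Theorem C

The mechanism is the exchange of axes in Kifer's example [Ki]. Here it is produced by two small shears.

Let $\Sigma=\{0,1,\dots,\infty\}\times[0,1]$. From $(i,u)$, the chain *advances* to $(i+1,u)$ with probability $1/3$. Otherwise it *renews* to $(0,u')$, with $u'$ uniform. This gives (1.1) with $\rho=1/3$.

Let $D=\operatorname{diag}(2,1/2)$. Put $A(x,y)=D$ if the first coordinate of $y$ is $0$, and $A(x,y)=D^{-1}$ otherwise. These matrices are i.i.d., and $L_1(A)=\lambda:=\frac13\log2$.

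Fix $j\ge2$ and $\epsilon=2^{-j}$. For $0<q<\epsilon$ and $0\le t\le2\epsilon$, let $B_{q,t}=A$, except that for $u<q$
$$B_{q,t}(x,(1,u))=D^{-1}\begin{pmatrix}1&0\\\epsilon&1\end{pmatrix},\qquad B_{q,t}(x,(j,u))=\begin{pmatrix}1&-t\\0&1\end{pmatrix}D^{-1}.$$
Then $\|B_{q,t}-A\|_\infty\le4\epsilon$. For $u<q$, the product $H_t$ along $(0,u)\to\dots\to(j,u)$ has upper left entry $\epsilon-t$. We keep $j$ fixed and let $q\to0$.

**The exponent drops at $t=\epsilon$.** Let $n=\lfloor1/q\rfloor$. The number of modified steps in $[0,n]$ has mean at most $1$. By the law of large numbers on the stretches between them, $\frac1n\log\|B_{q,\epsilon}^n\|\le\lambda+o(1)$ in probability.

Consider the event that the initial label is at least $q$, that exactly one renewal in $[1,n]$ has label less than $q$, that it occurs in $[n/3,2n/3]$, and that it is followed by $j$ advances. Its probability is at least some $c_j>0$ independent of $q$. On this event
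$$B_{q,\epsilon}^n=\operatorname{diag}(e^{S'},e^{-S'})\,H_\epsilon\operatorname{diag}(e^S,e^{-S}),$$
where $S$ and $S'$ lie in $[\lambda n/3,2\lambda n/3]$ up to errors that are $o(n)$ in probability. Since $(H_\epsilon)_{11}=0$, the logarithm of the norm is at most $\lambda n/3+o(n)$. Therefore
$$L_1(B_{q,\epsilon})\le a_n(B_{q,\epsilon})\le\lambda-\tfrac23\lambda c_j+o(1).$$

**It does not drop at some nearby $t$.** The entry $P_n(t)=(B_{q,t}^n)_{11}$ is a polynomial in $t$ whose degree has mean at most $qn$. The cocycle $B_{q,0}$ is lower triangular with the same diagonal as $A$, so $\mathbb E\log|P_n(0)|=n\lambda$.

Let $I=[\epsilon,\epsilon+q]$. For every complex $\zeta\ne0$,
$$\frac1q\int_I\log|1-t/\zeta|\,dt\ge\log\frac q{4e},$$
as one sees by treating $|\zeta|\ge2$ and $|\zeta|<2$ separately. Factor $P_n$, take expectations, divide by $n$, and let $n\to\infty$:
$$\frac1q\int_IL_1(B_{q,t})\,dt\ge\lambda-q\log\frac{4e}q.$$
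So some $t_q\in I$ satisfies $L_1(B_{q,t_q})\ge\lambda-o(1)$.

The cocycles $B_{q,t_q}$ and $B_{q,\epsilon}$ are at distance at most $2q\to0$, while their exponents stay a fixed distance apart. Both lie within $4\cdot2^{-j}$ of $A$, and $j$ is arbitrary. ∎
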